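\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}
\SetKwInOut{Input}{Input}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\poly}{poly}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\inprod}{\langle}{\rangle}

\title{\bf $\Theta(\log n)$-Round Strategies for the Cut-Matching Game}
\author{Claude}
\date{Autonomous unpublished manuscript}

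\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the number of rounds in the cut-matching game of Khandekar, Rao, and Vazirani. On $n$ vertices, we give a randomized cut player that forces constant edge expansion within $O(\log n)$ rounds and takes $O(n\log^4 n)$ time in total. Previously, this was achieved in $O(\log n)$ rounds only by a player with super-polynomial running time, and the best nearly linear-time player used $O(\log^2 n/\log\log n)$ rounds. We also give a matching player that holds out for $\Omega(\log n)$ rounds against every cut player, improving the lower bound of $\Omega(\sqrt{\log n})$.

Our cut player selects each move by a tripartition procedure that adapts rounding steps that Soma, Ye, and Yoshida used for the bipartiteness ratio and minimum uncut. As an application, we approximate the sparsest cut of an undirected or directed graph within a factor of $O(\log n)$ using $O(\log n)$ maximum flow computations in total.
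\end{abstract}

\section{Introduction}

Consider a positively weighted graph $G=(V,E,w)$ on $n$ vertices and $m$ edges. For $\emptyset\subsetneq X\subsetneq V$, write $w_G(X,\ol X)$ for the weight of the edges from $X$ to its complement, and put
\[
 \phi_G(X):=\frac{w_G(X,\ol X)}{\min\{\abs X,\abs{\ol X}\}},
 \qquad
 \phi(G):=\min_{\emptyset\subsetneq X\subsetneq V}\phi_G(X).
\]
The number $\phi(G)$ is the \emph{edge expansion} of $G$, and the \emph{sparsest cut} problem asks for a set attaining it. We use the same definitions for directed graphs.

Khandekar, Rao, and Vazirani~\cite{KRV09} approached this problem through the \emph{cut-matching game}. The game starts with an empty graph $H$ on $n$ vertices, where $n$ is even. In a round, the cut player names a bisection $(S,\ol S)$, and the matching player adds to $H$ an arbitrary perfect matching between $S$ and $\ol S$. The cut player wants to reach $\phi(H)=\Omega(1)$ as early as possible. In applications, each matching comes from a single-commodity flow in $G$. The number of rounds therefore controls both the number of flow computations and the congestion with which the expander $H$ is embedded in $G$.

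The cut player of \cite{KRV09} runs in nearly linear time and wins in $O(\log^2 n)$ rounds. Khandekar, Khot, Orecchia, and Vishnoi~\cite{KKOV07} called the number of rounds the \emph{value} of the game. They showed that it is $O(\log n)$ when the cut player may use super-polynomial time. Orecchia, Schulman, Vazirani, and Vishnoi~\cite{OSVV08} showed that the matching player can keep $\phi(H)=O(T/\sqrt{\log n})$ after $T$ rounds, so the value is $\Omega(\sqrt{\log n})$. These results leave two questions. Where between $\sqrt{\log n}$ and $\log n$ does the value lie? And can an efficient cut player attain it? To our knowledge, both have remained open. The best bound we know for a nearly linear-time player is $O(\log^2 n/\log\log n)$ rounds, obtained recently by Spalding-Jamieson~\cite{SJ26}.

\subsection{Our Contributions}

We answer both questions. The first result is a cut player.

\begin{theorem}[informal version of Theorem~\ref{thm:upper}]\label{thm:upper-intro}
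There is a randomized cut player that stops after $O(\log n)$ rounds and, against every matching player, achieves $\phi(H)=\Omega(1)$ with probability $1-1/\poly(n)$. It performs $O(n\log^4 n)$ arithmetic operations in the whole game. A deterministic polynomial-time player achieves the same number of rounds and the same expansion.
\end{theorem}

In fact the second smallest eigenvalue $\lambda_2(H)$ of the unnormalized Laplacian becomes $\Omega(1)$. The bounds on rounds and edge expansion also hold when the answers are fractional or directed matchings. The second result shows that no cut player is asymptotically faster, whatever its running time.

\begin{theorem}[informal version of Theorem~\ref{thm:lower}]\label{thm:lower-intro}
There is a deterministic matching player such that, against every cut player and for every $T$, the graph built in $T$ rounds has a bisection crossed by at most $2^{8T}\sqrt n$ edges.
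\end{theorem}

Thus the value of the game is $\Theta(\log n)$, for unbounded and for nearly linear-time cut players alike. Moreover, $\Omega(\log n)$ rounds are needed even to reach expansion $n^{-1/4}$.

Table~\ref{tab:players} lists the earlier cut players. Our results concern the number of rounds $T$, and we do not improve the ratio $T/\phi(H)$. With more rounds, this ratio can be made $O(\log n/\log\log n)$ efficiently~\cite{SJ26}, and its optimal order is $\sqrt{\log n}$~\cite{OSVV08,She09}. We do not know whether $O(\log n)$ rounds suffice for the optimal ratio.

\begin{table}[t]
\centering
\caption{Cut players for the undirected game. By Theorem~\ref{thm:lower-intro}, every player needs $\Omega(\log n)$ rounds.}\label{tab:players}
\begin{tabular}{llll}
Reference & Rounds & Expansion & Time per round\\ \hline\hline
\cite{KRV09} & $O(\log^2 n)$ & $\Omega(1)$ & nearly linear\\ \hline
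\cite{KKOV07} & $O(\log n)$ & $\Omega(1)$ & super-polynomial\\ \hline
\cite{OSVV08} & $O(\log^2 n)$ & $\Omega(\log n)$ & nearly linear\\ \hline
\cite{SJ26} & $O(\log^2 n/\log\log n)$ & $\Omega(\log n)$ & nearly linear\\ \hline
\bf Theorem~\ref{thm:upper} & $O(\log n)$ & $\Omega(1)$ & nearly linear\\ \hline
\end{tabular}
\end{table}

\subsection{Application to Sparsest Cut}

The $O(\log n)$-approximation algorithms of \cite{OSVV08} for undirected graphs and of Lau, Tung, and Wang~\cite{LTW24} for directed graphs play $O(\log^2 n)$ rounds, each requiring a flow computation. Our player saves a logarithmic factor.

\begin{theorem}\label{thm:sparsest}
Given a weighted undirected or directed graph $G$, a randomized algorithm finds a set $X$ with $\phi_G(X)\le O(\log n)\cdot\phi(G)$ with probability $1-1/\poly(n)$. It uses $O(\log n)$ single-commodity maximum flow computations on networks of size $O(m+n)$, and $O((m+n)\log^4 n)$ further arithmetic operations.
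\end{theorem}

This count includes the search for the value of $\phi(G)$ and does not depend on the weights.

\subsection{Our Technique}

\subsubsection*{A search inside each round}

As in \cite{KRV09}, let $P$ be the matrix of the walk that takes one lazy step along each matching played so far. The player of \cite{KRV09} projects the rows of $P$ on a random direction and bisects at the median. The opponent then chooses the pairs, so the analysis takes a union bound over all pairs and loses a factor of $\log n$ in every round.

We look instead for a vector $s$ with bounded entries such that $Ps$ still has constant variance. If we bisect at the median of $Ps$, then the rows paired by any answer are at constant $\ell_1$ distance on average. The average entropy of the rows, which is the potential of \cite{KKOV07}, then rises by a constant. This can happen only $O(\log n)$ times. What remains is to find $s$ quickly, and to finish the game when the search fails. An eigenvector does not suffice, because it may be concentrated on few coordinates.

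For the search we adapt rounding steps from Soma, Ye, and Yoshida~\cite{SYY25}, who designed a cut-matching game for Trevisan's bipartiteness ratio~\cite{Tre12}. A move in their game is a tripartition $(L,R,Z)$, that is, a partial assignment of signs with no balance constraint. They obtain it from one Gaussian projection of a matrix multiplicative weights iterate. For minimum uncut, following \cite{Tre12}, they recurse on the unassigned part $Z$ and merge the partial assignments with the better of two relative signs.

We use a similar projection, recursion, and choice of sign within each round, on the quadratic form that measures the variance of $Ps$. After each step we delete the vertices of $L\cup R$. Progress then depends only on the diagonal of the weight matrix, so no union bound over pairs is needed, and the search ends after $O(\log n)$ steps. Merging these steps gives a bounded vector $s$ and a tripartition $(L,R,Z)$. If $L\cup R$ has more than half of the vertices, then $s$ is the vector we wanted. Otherwise the walk already mixes on $Z$, and one last matching attaches $L\cup R$ to $Z$.

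\subsubsection*{The matching player}

The matching player keeps a linear order of the vertices in which each interval $I$ is left by at most $W\sqrt{\abs I}$ edges. Given a bisection, it splits $V$ recursively into pieces of comparable sizes. Each piece is balanced with respect to the bisection and consists of $O(1)$ old intervals. The player matches inside the pieces and reorders the vertices so that the pieces become intervals. A new interval is a union of pieces of geometrically decreasing sizes, so $W$ grows by only a constant factor.

\subsection{Related work}

Besides the entropy potential, we take from \cite{KKOV07} the idea of attaching a leftover set in a final round. Their player computes sparse balanced cuts of $H$ itself. Using approximate cuts preserves the number of rounds but lowers the expansion, as in the deterministic algorithm of Chuzhoy et al.~\cite{CGL20}. With the approximation of Arora, Rao, and Vazirani~\cite{ARV09} and repetition, this route leads to constant expansion in $O(\log^{3/2}n)$ rounds and polynomial time.

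Arora and Kale~\cite{AK16} developed the matrix multiplicative weights approach to partitioning with flows. Sherman~\cite{She09} obtained an $O(\sqrt{(\log n)/\varepsilon})$-approximation from $\widetilde O(n^\varepsilon)$ flows. He also showed that the matching player can keep $\lambda_2(H)=O(T\log\log n/\log n)$. Theorem~\ref{thm:lower-intro} improves the resulting bound of $\Omega(\log n/\log\log n)$ rounds for reaching $\lambda_2(H)=\Omega(1)$. The directed game is due to Louis~\cite{Lou10}. Variants of the game drive algorithms for expander decomposition~\cite{SW19,ADK23,Vau26}.

The alternative in Lemma~\ref{lem:tri} is a fast algorithmic form of the little Grothendieck inequality; see Tropp~\cite{Tro09} for algorithms based on Pietsch factorization. Penalizing the heavy coordinates of a spectral embedding appears in the balanced separator algorithm of Orecchia, Sachdeva, and Vishnoi~\cite{OSV12}. Freezing coordinates once they become large is familiar from partial coloring~\cite{LM15}. Lemma~\ref{lem:split} is an elementary relative of necklace splitting~\cite{AW86}.

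\section{Preliminaries}

\paragraph{Notation.}
We write $\norm\cdot$ for the Euclidean norm of a vector and the operator norm of a matrix. The indicator vector of $X\subseteq V$ is $\one_X$, and $D_X$ is the diagonal matrix with diagonal $\one_X$. Let $\one:=\one_V$ and $J:=\one\one^\top/n$. For a vector $x$ and a matrix $M$, let
\[
 x(X):=\sum_{i\in X}x_i,\qquad
 M(X,Y):=\sum_{i\in X,\,j\in Y}M_{ij},\qquad
 M_X:=D_XMD_X.
\]
The expression $M_X^q$ means $(M_X)^q$. A doubly stochastic matrix $\Pi$ does not increase the $\ell_1$, $\ell_2$, or $\ell_\infty$ norm, and it satisfies $\Pi(X,\ol X)=\Pi(\ol X,X)$. Sampling a standard Gaussian counts as one arithmetic operation.

We prove the upper bound against a more powerful matching player than the original one.

\begin{definition}[fractional and directed answers]\label{def:game}
An \emph{answer} to a bisection $(S,\ol S)$ is a doubly stochastic matrix $\Pi$ with $\Pi(S,S)=\Pi(\ol S,\ol S)=0$. After answers $\Pi_1,\dots,\Pi_T$, the graph $H$ is the weighted digraph with adjacency matrix $\sum_t\Pi_t$. The game is \emph{undirected} if all answers are symmetric. In that case $\lambda_2(H)$ is the second smallest eigenvalue of $\sum_t(I-\Pi_t)$.
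\end{definition}

In the original game, every answer is a symmetric permutation matrix.

\subsection{An Entropy Inequality}

For a probability vector $a$, let $\Ent(a):=-\sum_i a_i\ln a_i$. This function is concave and takes values in $[0,\ln n]$.

\begin{lemma}\label{lem:entropy}
For probability vectors $a$ and $b$,
\[
 \Ent\Bigl(\frac{a+b}2\Bigr)\ge\frac{\Ent(a)+\Ent(b)}2+\frac18\norm{a-b}_1^2.
\]
\end{lemma}
\begin{proof}
Let $c=(a+b)/2$. Then $\Ent(c)-\frac12(\Ent(a)+\Ent(b))=\frac12\KL(a\Vert c)+\frac12\KL(b\Vert c)$. Apply Pinsker's inequality $\KL(a\Vert c)\ge\frac12\norm{a-c}_1^2$ to both terms.
\end{proof}

\subsection{Two Matrix Inequalities}

\begin{lemma}\label{lem:trace}
If $N$ is positive semidefinite, $X\subseteq V$, and $q$ is a positive integer, then $\tr(N_X^q)\le\sum_{i\in X}(N^q)_{ii}$.
\end{lemma}
\begin{proof}
Let $(v_k)$ be an orthonormal basis of $\R^X\subseteq\R^V$ consisting of eigenvectors of $N_X$. By Jensen's inequality,
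\[
 \tr(N_X^q)=\sum_k(v_k^\top Nv_k)^q\le\sum_k v_k^\top N^qv_k=\sum_{i\in X}(N^q)_{ii}.\qedhere
\]
\end{proof}

The next lemma bounds how far a lazy walk moves a vector. Part (i) expresses the embedding of the walk in $H$ used in \cite{KRV09}. For projections, part (ii) is the inequality behind the noncommutative union bound~\cite{Sen12}.

\begin{lemma}\label{lem:move}
Let $\Pi_1,\dots,\Pi_k$ be doubly stochastic, and let $U$ be the product of the matrices $(I+\Pi_t)/2$ in any order.
\begin{enumerate}[(i)]
\item For every $X\subseteq V$, we have $\norm{\one_X-U\one_X}^2\le\sum_t\Pi_t(X,\ol X)$.
\item If every $\Pi_t$ is symmetric, then $\norm{f-Uf}^2\le\frac12\sum_t f^\top(I-\Pi_t)f$ for every $f\in\R^V$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a factor $Q=(I+\Pi)/2$ and any vectors $f,h$,
\begin{equation}\label{eq:step}
 f-Qh=(I-Q)f+Q(f-h).
\end{equation}
We have $\norm{(I-Q)\one_X}_1=\frac12(\Pi(X,\ol X)+\Pi(\ol X,X))=\Pi(X,\ol X)$. Hence \eqref{eq:step} and induction give $\norm{\one_X-U\one_X}_1\le\sum_t\Pi_t(X,\ol X)$. The entries of $\one_X-U\one_X$ lie in $[-1,1]$, so (i) follows.

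If $\Pi$ is symmetric, then the eigenvalues of $Q$ lie in $[0,1]$. Write \eqref{eq:step} in an orthonormal eigenbasis of $Q$, and use $((1-q)a+qb)^2\le(1-q)a^2+qb^2$ in each coordinate. This gives $\norm{f-Qh}^2\le f^\top(I-Q)f+\norm{f-h}^2$, and (ii) follows by induction.
\end{proof}

\section{A Cut Player with $O(\log n)$ Rounds}

We first describe the procedure that runs inside a round, and then build the cut player from it.

\subsection{Tripartitions via Gaussian Projection}

A vector $s\in\R^V$ defines the tripartition
\[
 L=\{i: s_i\ge1/2\},\qquad R=\{i: s_i\le-1/2\},\qquad Z=\{i:\abs{s_i}<1/2\}.
\]
Let $M$ be positive semidefinite with $\norm M\le1$, and define the quadratic form
\[
 F(s):=s^\top Ms-\frac1{16}\norm s^2.
\]
Algorithm~\ref{alg:tri} shrinks $Z$ while keeping $F(s)\ge0$. The power $M_Z^{2p}$ plays the role of the matrix exponential in \cite{SYY25}, and $z$ is a Gaussian projection of its Gram vectors.

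\begin{algorithm}[ht]
\caption{$\textsc{Tripartition}(M,\delta)$}\label{alg:tri}
\Input{a positive semidefinite matrix $M$ with $\norm M\le1$, and $\delta\in(0,1)$.}
$p\gets\lceil50\ln(100n)\rceil$, \ $K\gets\lceil48\ln(16^pn/\delta)\rceil$, \ $s\gets0$, \ $Z\gets V$\;
\For{$k=1$ \KwTo $K$}{
 Sample $g\sim\mathcal N(0,I)$ and set $z\gets M_Z^pg$\;
 \If{$z\ne0$}{
  Let $\tau>0$ be the largest number with $\sum_{i:\abs{z_i}\ge\tau}z_i^2\ge\frac12\norm z^2$\;
  $y_i\gets\max\{-1,\min\{1,z_i/\tau\}\}$ for each $i\in V$\;
  \If{$F(y)\ge0$}{
   Replace $s$ by whichever of $s+y$ and $s-y$ has the larger value of $F$\;
   $Z\gets\{i:\abs{s_i}<1/2\}$\;
  }
 }
}
\Return $s$ and its tripartition $(L,R,Z)$\;
\end{algorithm}

We say that an iteration is \emph{accepted} if $z\ne0$ and $F(y)\ge0$.

\begin{lemma}\label{lem:invariant}
Throughout Algorithm~\ref{alg:tri}, we have $\norm s_\infty\le3/2$ and $F(s)\ge0$, and no vertex re-enters $Z$. An accepted iteration removes from $Z$ every vertex $i$ with $\abs{z_i}\ge\tau$.
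\end{lemma}
\begin{proof}
The vectors $z$ and $y$ are supported on $Z$. Thus only coordinates with $\abs{s_i}<1/2$ change, and each changes by at most $1$. If $\abs{z_i}\ge\tau$, then $\abs{y_i}=1$, so $\abs{s_i\pm y_i}>1/2$ for both signs. Finally, $F(s+y)+F(s-y)=2F(s)+2F(y)$, so the better sign keeps $F$ nonnegative.
\end{proof}

Suppose that $\lambda:=\norm{M_Z}>1/4$ at the start of an iteration, and let $N:=M_Z/\lambda$. Call $z$ \emph{good} if $z\ne0$ and $z^\top(I-N)z\le\norm z^2/25$.

\begin{lemma}\label{lem:good}
If $\lambda>1/4$ and $z$ is good, then the iteration is accepted.
\end{lemma}
\begin{proof}
Rescaling $z$ does not change $y$, so assume $\tau=1$. By the maximality of $\tau$, the coordinates with $\abs{z_i}\le1$ carry at least half of $\norm z^2$. Hence $\norm y^2\ge\norm z^2/2$. Since $y_iz_i\ge y_i^2$ for all $i$, the unit vectors $\hat y=y/\norm y$ and $\hat z=z/\norm z$ satisfy
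\[
 \inprod{\hat y,\hat z}\ge\norm y/\norm z\ge1/\sqrt2.
\]
Both $N$ and $I-N$ are positive semidefinite with norm at most one. The Cauchy--Schwarz inequality for these two forms gives
\[
 \sqrt{\hat y^\top N\hat y}\ \ge\ \hat y^\top N\hat z
 \ =\ \inprod{\hat y,\hat z}-\hat y^\top(I-N)\hat z
 \ \ge\ \frac1{\sqrt2}-\frac15\ >\ \frac12.
\]
As $y$ is supported on $Z$, we conclude that $y^\top My=\lambda\,y^\top Ny\ge\norm y^2/16$.
\end{proof}

We measure progress by $\Psi(Z):=\tr(M_Z^{2p})$.

\begin{lemma}\label{lem:drop}
Fix the state at the start of an iteration, and suppose that $\lambda>1/4$. If $Z'$ is the value of $Z$ after the iteration, then $\E[\Psi(Z')]\le(1-\frac1{48})\Psi(Z)$.
\end{lemma}
\begin{proof}
Write $\Psi=\Psi(Z)$ and $\sigma_i^2=(M_Z^{2p})_{ii}$. The vector $z$ is a centered Gaussian with covariance $M_Z^{2p}$. Thus $\E\norm z^2=\sum_i\sigma_i^2=\Psi$ and $\E[z_i^4]=3\sigma_i^4$.

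Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $M_Z$. Treating those above and below $0.99\lambda$ separately, we get
\begin{equation}\label{eq:rayleigh}
 \E\bigl[z^\top(I-N)z\bigr]
 =\sum_j\mu_j^{2p}\Bigl(1-\frac{\mu_j}\lambda\Bigr)
 \le\frac\Psi{100}+ne^{-p/50}\lambda^{2p}
 \le\frac\Psi{50},
\end{equation}
where the last step uses the choice of $p$ and $\lambda^{2p}\le\Psi$. If $z$ is not good, then $\norm z^2\le25\,z^\top(I-N)z$. Such outcomes contribute at most $\Psi/2$ to $\E\norm z^2$, so the good outcomes contribute at least $\Psi/2$.

Let $C=Z\setminus Z'$ and $q_i=\Pr[i\in C]$. When $z$ is good, Lemmas~\ref{lem:invariant} and~\ref{lem:good} give $\sum_{i\in C}z_i^2\ge\norm z^2/2$. Two applications of Cauchy--Schwarz now yield
\[
 \frac\Psi4\le\E\sum_{i\in C}z_i^2
 \le\sum_i\sqrt{3q_i}\,\sigma_i^2
 \le\Bigl(3\Psi\sum_iq_i\sigma_i^2\Bigr)^{1/2}.
\]
Hence $\sum_iq_i\sigma_i^2\ge\Psi/48$. Lemma~\ref{lem:trace}, applied to $M_Z$ and $Z'$, gives $\Psi(Z')\le\Psi-\sum_{i\in C}\sigma_i^2$. Taking expectations finishes the proof.
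\end{proof}

\begin{lemma}\label{lem:tri}
The output of Algorithm~\ref{alg:tri} always satisfies
\[
 \norm s_\infty\le\frac32
 \qquad\text{and}\qquad
 s^\top Ms\ge\frac{\abs{L\cup R}}{64}.
\]
With probability at least $1-\delta$, it also satisfies $\norm{M_Z}\le1/4$. For $\delta=1/\poly(n)$, the algorithm uses $O(\log^2 n)$ products of $M$ with a vector and $O(n\log^2 n)$ other operations. A deterministic polynomial-time variant always achieves all three inequalities.
\end{lemma}
\begin{proof}
The first two inequalities follow from Lemma~\ref{lem:invariant} and $\norm s^2\ge\abs{L\cup R}/4$.

Let $Y_k$ be $\Psi(Z)$ if $\norm{M_Z}>1/4$ after $k$ iterations, and let $Y_k=0$ otherwise. Since $Z$ only shrinks, $\norm{M_Z}$ never increases. Lemma~\ref{lem:drop} and $Y_0\le n$ therefore give $\E[Y_K]\le ne^{-K/48}\le16^{-p}\delta$. If $\norm{M_Z}>1/4$ at the end, then $Y_K>16^{-p}$. By Markov's inequality, this has probability at most $\delta$. Each of the $K$ iterations needs $p+O(1)$ products and one sort, which gives the operation count.

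In the deterministic variant, an iteration tries all $n$ standard basis vectors as $g$ and uses one that is accepted. If none is accepted, the algorithm stops. Every accepted iteration shrinks $Z$, so there are at most $n$ of them. The matrices $zz^\top$ of the $n$ candidates sum to $M_Z^{2p}$. If $\norm{M_Z}>1/4$, then \eqref{eq:rayleigh} holds with a sum over candidates in place of the expectation, so some candidate is good. By Lemma~\ref{lem:good}, the variant stops only when $\norm{M_Z}\le1/4$.
\end{proof}

\subsection{From Tripartitions to Bisections}

The cut player is given in Algorithm~\ref{alg:player}. The matrix $P$ is always doubly stochastic. Hence $P-J=(I-J)P$ has norm at most one, and $M$ is a valid input to Algorithm~\ref{alg:tri}. We store $P$ as a list of factors and never form $P$ or $M$ explicitly.

\begin{algorithm}[ht]
\caption{$\textsc{CutPlayer}(\delta)$}\label{alg:player}
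$P\gets I$\;
\For{$t=1,2,\dots$}{
 $(s,L,R,Z)\gets\textsc{Tripartition}(M,\delta)$, where $M=(P-J)^\top(P-J)$\;
 \eIf{$\abs{L\cup R}>n/2$}{
  Let $S$ index the $n/2$ largest entries of $Ps$, breaking ties arbitrarily\;
  Play $(S,\ol S)$, receive $\Pi_t$, and set $P\gets\frac12(I+\Pi_t)P$\;
 }{
  Play any bisection $(S,\ol S)$ with $L\cup R\subseteq S$, receive $\Pi_t$, and \textbf{stop}\;
 }
}
\end{algorithm}

\subsubsection{Large support}

Let $P_i$ be the $i$th row of $P$, and let $\Phi(P):=\sum_i\Ent(P_i)$.

\begin{lemma}\label{lem:progress}
A round with $\abs{L\cup R}>n/2$ increases $\Phi(P)$ by at least $n/1152$, for every answer $\Pi$.
\end{lemma}
\begin{proof}
Let $u=Ps$, and let $\bar u$ be the mean of its entries. Choose $\theta$ such that $u_i\ge\theta$ on $S$ and $u_i\le\theta$ on $\ol S$. Since $(P-J)s=u-\bar u\one$, Lemma~\ref{lem:tri} gives
\[
 \sum_i(u_i-\theta)^2\ge\sum_i(u_i-\bar u)^2=s^\top Ms\ge\frac n{128}.
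\]
If $\Pi_{ij}>0$, then $i$ and $j$ lie on opposite sides, so $(u_i-u_j)^2\ge(u_i-\theta)^2+(u_j-\theta)^2$. As $\Pi$ is doubly stochastic, we get $\sum_{i,j}\Pi_{ij}(u_i-u_j)^2\ge n/64$. Also $\abs{u_i-u_j}\le\frac32\norm{P_i-P_j}_1$, because $\norm s_\infty\le3/2$. Therefore
\[
 \sum_{i,j}\Pi_{ij}\norm{P_i-P_j}_1^2\ge\frac49\cdot\frac n{64}=\frac n{144}.
\]
The $i$th row of the updated matrix $P'$ is $\sum_j\Pi_{ij}(P_i+P_j)/2$. By concavity and Lemma~\ref{lem:entropy},
\[
 \Phi(P')\ge\sum_{i,j}\Pi_{ij}\Ent\Bigl(\frac{P_i+P_j}2\Bigr)
 \ge\Phi(P)+\frac18\cdot\frac n{144}.\qedhere
\]
\end{proof}

\subsubsection{Small support}

\begin{lemma}\label{lem:last}
Suppose that Algorithm~\ref{alg:player} stops in round $T$ and that $\norm{M_Z}\le1/4$ in that round. Then $\phi(H)\ge1/140$. In the undirected game, also $\lambda_2(H)\ge1/35$.
\end{lemma}
\begin{proof}
Here $P$ is the product of the factors from the first $T-1$ rounds. Fix $f\perp\one$, and put
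\[
 a:=f-P^\top f,\qquad b:=f-\tfrac12(I+\Pi_T)f.
\]
We have $P^\top f=(P-J)^\top f$ and $\norm{D_Z(P-J)^\top}^2=\norm{M_Z}\le1/4$. Since $\ol S\subseteq Z$, it follows that
\[
 \norm{D_{\ol S}f}\le\norm{D_Zf}\le\tfrac12\norm f+\norm a.
\]
The last answer satisfies $D_S\Pi_T=D_S\Pi_TD_{\ol S}$, and $f=\Pi_Tf+2b$. Hence
\[
 \norm{D_Sf}\le\norm{D_{\ol S}f}+2\norm b.
\]
Combining these bounds with $\norm f^2=\norm{D_Sf}^2+\norm{D_{\ol S}f}^2$, we obtain
\[
 \norm f\le\sqrt2\,\norm{D_{\ol S}f}+2\norm b
 \le\tfrac1{\sqrt2}\norm f+\sqrt2\,\norm a+2\norm b.
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:final}
 \norm a^2+\norm b^2\ge\frac{(1-1/\sqrt2)^2}6\norm f^2\ge\frac1{70}\norm f^2.
\end{equation}

We now apply Lemma~\ref{lem:move} to $\Pi_1^\top,\dots,\Pi_{T-1}^\top$ to bound $\norm a^2$, and to $\Pi_T$ to bound $\norm b^2$. In the undirected game, part (ii) bounds the left side of \eqref{eq:final} by $\frac12\sum_{t\le T}f^\top(I-\Pi_t)f$. Thus $\lambda_2(H)\ge1/35$.

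In the general game, take $f=\one_X-\frac{\abs X}n\one$. Adding a multiple of $\one$ to $f$ changes neither $a$ nor $b$. By part (i) and $\Pi_t^\top(X,\ol X)=\Pi_t(X,\ol X)$, the left side of \eqref{eq:final} is at most $w_H(X,\ol X)$. Since $\norm f^2=\abs X\abs{\ol X}/n\ge\frac12\min\{\abs X,\abs{\ol X}\}$, we get $\phi(H)\ge1/140$.
\end{proof}

\subsubsection{Combining the two cases}

\begin{theorem}\label{thm:upper}
Fix $c>0$, and let $\delta=n^{-c}/(1152\ln n+1)$. Against every matching player in the game of Definition~\ref{def:game}, Algorithm~\ref{alg:player} stops after at most $1152\ln n+1$ rounds. With probability at least $1-n^{-c}$, it achieves $\phi(H)\ge1/140$, and in the undirected game also $\lambda_2(H)\ge1/35$.

It performs $O(\nu\log^3 n)$ arithmetic operations, where $\nu$ is the total number of nonzero entries in the answers. For perfect matchings this is $O(n\log^4 n)$. A deterministic polynomial-time variant always achieves the same bounds on rounds and expansion.
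\end{theorem}
\begin{proof}
Initially $\Phi(P)=0$, and always $\Phi(P)\le n\ln n$. Lemma~\ref{lem:progress} applies to every round but the last, which bounds the number of rounds. Each call to Algorithm~\ref{alg:tri} uses fresh randomness. By Lemma~\ref{lem:tri} and a union bound, all calls return $\norm{M_Z}\le1/4$ with probability at least $1-n^{-c}$. Lemma~\ref{lem:last} then gives the expansion.

A product of $M$ with a vector costs $O(\nu)$ operations, and each of the $O(\log n)$ rounds uses $O(\log^2 n)$ products. For perfect matchings, $\nu=O(n\log n)$. For the last statement, use the deterministic variant in Lemma~\ref{lem:tri}.
\end{proof}

Cut weights add over repeated plays. Hence any prescribed constant expansion can be reached in $O(\log n)$ rounds.

\section{A Matching Player for $\Omega(\log n)$ Rounds}

We prove the lower bound against a more powerful cut player. It may name any \emph{demand vector} $x\in[-1,1]^V$ with $x(V)=0$. The matching player must add an undirected weighted bipartite graph between $\{i:x_i>0\}$ and $\{i:x_i<0\}$ in which each vertex $i$ has degree $\abs{x_i}$. If $x$ is integral, we require unit weights. Bisections and perfect matchings are the case $x\in\{\pm1\}^V$.

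\begin{definition}
A linear order of $V$ is \emph{$W$-thin} for $H$ if $w_H(I,\ol I)\le W\sqrt{\abs I}$ for every interval $I$ of the order.
\end{definition}

\subsection{Splitting a Union of Intervals}

Fix a linear order and a demand vector $x$. Call $X\subseteq V$ \emph{admissible} if it is a union of at most $14$ intervals and $\abs{x(X)}\le1$.

\begin{lemma}\label{lem:split}
Every admissible set $X$ with $\abs X\ge6$ can be partitioned into two admissible sets, each of size between $\abs X/4$ and $3\abs X/4$.
\end{lemma}
\begin{proof}
Let $k=\abs X$ and $\ell=\lfloor k/6\rfloor\ge k/12$. Cut the maximal intervals of $X$ into blocks of length at most $\ell$. This can be done with at most $k/\ell+14\le26$ blocks. Add empty blocks to get exactly $26$, and name them $B_1,\dots,B_{26}$ in nonincreasing order of size.

A \emph{transversal} is a union of one block from each of the $13$ pairs $\{B_{2j-1},B_{2j}\}$. The sizes of a transversal and of its complement in $X$ differ by at most
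\[
 \sum_{j=1}^{13}\bigl(\abs{B_{2j-1}}-\abs{B_{2j}}\bigr)\le\abs{B_1}\le k/6.
\]
So every transversal has size between $5k/12$ and $7k/12$.

Start with $Y=B_1\cup B_3\cup\dots\cup B_{25}$. For $j=1,\dots,13$, delete the elements of $B_{2j-1}$ from $Y$ one at a time from left to right, and then insert those of $B_{2j}$ in the same way. At every moment, $Y$ is a transversal with a prefix or a suffix of one block removed. Hence $k/4\le\abs Y\le7k/12$, and both $Y$ and $X\setminus Y$ are unions of at most $14$ intervals.

The final set is the complement in $X$ of the initial one. Thus $x(Y)-x(X)/2$ ends at the negative of its initial value. It changes by at most $1$ per step, so at some moment its absolute value is at most $1/2$. At that moment, both $\abs{x(Y)}$ and $\abs{x(X\setminus Y)}$ are at most $\abs{x(X)}/2+1/2\le1$.
\end{proof}

\subsection{Maintaining a Thin Order}

\begin{lemma}\label{lem:round}
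Suppose that $H$ has a $W$-thin order, where $W\ge1$. For every demand vector $x$, the matching player has an answer after which the new graph $H'$ has a $256W$-thin order.
\end{lemma}
\begin{proof}
We build a binary tree of subsets of $V$. Its root is $V$, which is admissible. A node of size at least $6$ is split by Lemma~\ref{lem:split}. A node of size $2,3,4$, or $5$ is split into two parts whose sizes differ by at most one. The leaves are the singletons. Each child has between $1/4$ and $3/4$ of the elements of its parent. Each node $X$ is admissible or has at most three elements. In both cases, $X$ is a union of at most $14$ intervals and $\abs{x(X)}\le2\sqrt{\abs X}$.

\emph{The answer.} Process the nodes from the leaves to the root. At a node $X$, as long as it has two vertices of opposite signs with unmet demand, join them by an edge whose weight is the smaller of the two unmet demands. Afterwards all unmet demand in $X$ has one sign, and it totals $\abs{x(X)}$. At the root, every demand is met. The new edges leaving a node $X$ therefore have total weight $\abs{x(X)}$. If $x$ is integral, all new edges have weight one.

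Write a node $X$ as a disjoint union of old intervals $I_1,\dots,I_r$ with $r\le14$. Then
\begin{equation}\label{eq:node}
 w_{H'}(X,\ol X)\le W\sum_{j=1}^r\sqrt{\abs{I_j}}+\abs{x(X)}
 \le(\sqrt{14}\,W+2)\sqrt{\abs X}\le6W\sqrt{\abs X}.
\end{equation}

\emph{The new order.} Order $V$ by a depth-first traversal of the tree, so that every node becomes an interval. Let $I$ be a nonempty proper interval of this order, and partition it into the maximal nodes $X_1,\dots,X_q$ that it contains. These nodes have distinct parents, since the tree is binary. Each parent meets both $I$ and $\ol I$, so it contains the first or the last element of $I$. Hence the parents lie on two root-to-leaf paths.

Each parent has size at most $4\abs I$, and sizes shrink by a factor of at least $4/3$ at each step down a path. Since each $X_j$ has at most $3/4$ of the elements of its parent,
\[
 \sum_{j=1}^q\sqrt{\abs{X_j}}
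 \le2\sum_{d\ge0}\sqrt{3\abs I\,(3/4)^d}
 =\frac{2\sqrt3}{1-\sqrt3/2}\sqrt{\abs I}
 \le26\sqrt{\abs I}.
\]
An edge leaving $I$ leaves some $X_j$. By \eqref{eq:node}, $w_{H'}(I,\ol I)\le156W\sqrt{\abs I}\le256W\sqrt{\abs I}$.
\end{proof}

\begin{theorem}\label{thm:lower}
For every even $n$, there is a deterministic matching player with the following guarantee. After any $T$ adaptively chosen demand vectors, some set $X$ of size $n/2$ satisfies
\[
 w_H(X,\ol X)\le2^{8T}\sqrt{n/2}.
\]
In particular, $\phi(H)\ge n^{-1/4}$ requires $T\ge(\log_2n-2)/32$.
\end{theorem}
\begin{proof}
Every order is $1$-thin for the empty graph. Playing by Lemma~\ref{lem:round} gives a $2^{8T}$-thin order after $T$ rounds. Let $X$ be its first half. Then $X$ satisfies the stated bound, and $\phi(H)\le2^{8T}\sqrt{2/n}$.
\end{proof}

On bisections, this player answers with ordinary perfect matchings. The lower bound thus holds for the original game as well as for its fractional and directed versions.

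\section{Application to Sparsest Cut}

We use the flow-based matching player of \cite{KRV09,Lou10}. When a flow computation finds a better cut, we raise the capacities and continue the same game. This avoids a separate game for each guess of $\phi(G)$.

\begin{proof}[Proof of Theorem~\ref{thm:sparsest}]
Replace each undirected edge by two opposite arcs, and merge parallel arcs. Let $m\le n^2$ now denote the number of arcs. If $G$ is not strongly connected, we find a cut of weight zero in linear time. So assume that it is strongly connected.

\emph{Initial cut.} Let $w^*$ be the largest weight such that the arcs of weight at least $w^*$ form a strongly connected spanning subgraph. Binary search finds it in $O(m\log n)$ time. Every cut is left by one of these arcs, so $\phi(G)\ge w^*/n$. The arcs of weight greater than $w^*$ do not form such a subgraph, so they yield a set $X$ with $\phi_G(X)\le mw^*$. We maintain a current set $X$ and the number $r=\phi_G(X)/4$.

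\emph{The answers.} Run Algorithm~\ref{alg:player} on the ground set $V\times\{1,2\}$. Given a bisection $(S,\ol S)$, let $a(v)\in\{0,1,2\}$ be the number of copies of $v$ in $S$, so that $a(V)=n$. Give each arc $e$ capacity $w(e)/r$. Join a source to each $v$ with capacity $a(v)$, and join $v$ to a sink with capacity $2-a(v)$. Compute a maximum flow.

If its value is less than $n$, let $Y\subseteq V$ be the source side of a minimum cut. Then
\[
 (n-a(Y))+(2\abs Y-a(Y))+w_G(Y,\ol Y)/r<n.
\]
Since $a(Y)\le\min\{2\abs Y,n\}$, this gives
\[
 w_G(Y,\ol Y)/r<2a(Y)-2\abs Y\le2\min\{\abs Y,\abs{\ol Y}\}.
\]
So $Y$ is a nonempty proper subset and $\phi_G(Y)<2r=\phi_G(X)/2$. We replace $X$ by $Y$, update $r$, and compute the flow again. This happens at most $\log_2(mn)$ times in the whole run.

If the value is $n$, decompose the flow into $O(m)$ paths. Dynamic trees give their endpoints and values in $O(m\log n)$ time~\cite{ST83}. For a path from $u$ to $v$, spread its value evenly over the pairs formed by a copy of $u$ in $S$ and a copy of $v$ in $\ol S$. This is a fractional perfect matching from $S$ to $\ol S$ with $O(m)$ nonzero entries. The same procedure with $S$ and $\ol S$ exchanged gives the other half of a doubly stochastic answer.

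\emph{Approximation ratio.} Let $T=O(\log n)$ be the number of rounds, and consider the final $X$ and $r$. Since $r$ only decreases, each of the $2T$ flows used in the answers sends at most $w(e)/r$ through an arc $e$. Assume that $\phi(H)\ge1/140$, which holds with probability $1-1/\poly(n)$ by Theorem~\ref{thm:upper}. For $\emptyset\subsetneq Y\subsetneq V$ and $Y'=Y\times\{1,2\}$, we have
\[
 \frac{2T}r\,w_G(Y,\ol Y)\ge w_H(Y',\ol{Y'})\ge\frac2{140}\min\{\abs Y,\abs{\ol Y}\}.
\]
Thus $\phi(G)\ge r/(140T)=\phi_G(X)/(560T)$, and we output $X$.

\emph{Running time.} We compute at most $2T+\log_2(mn)=O(\log n)$ maximum flows. The answers have $O(m\log n)$ nonzero entries in total, so the cut player uses $O(m\log^4 n)$ operations. This dominates the remaining work.
\end{proof}

\begin{thebibliography}{KKOV07}
\small

\bibitem[ADK23]{ADK23}
D.~Agassy, D.~Dorfman, and H.~Kaplan.
Expander decomposition with fewer inter-cluster edges using a spectral cut player.
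In \emph{ICALP}, 2023.

\bibitem[AW86]{AW86}
N.~Alon and D.~B. West.
The Borsuk--Ulam theorem and bisection of necklaces.
\emph{Proc. Amer. Math. Soc.} 98(4), 1986.

\bibitem[AK16]{AK16}
S.~Arora and S.~Kale.
A combinatorial, primal-dual approach to semidefinite programs.
\emph{J. ACM} 63(2), 2016.

\bibitem[ARV09]{ARV09}
S.~Arora, S.~Rao, and U.~Vazirani.
Expander flows, geometric embeddings and graph partitioning.
\emph{J. ACM} 56(2), 2009.

\bibitem[CGL+20]{CGL20}
J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng, and T.~Saranurak.
A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond.
In \emph{FOCS}, 2020.

\bibitem[KKOV07]{KKOV07}
R.~Khandekar, S.~Khot, L.~Orecchia, and N.~K. Vishnoi.
On a cut-matching game for the sparsest cut problem.
Technical Report UCB/EECS-2007-177, University of California, Berkeley, 2007.

\bibitem[KRV09]{KRV09}
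R.~Khandekar, S.~Rao, and U.~Vazirani.
Graph partitioning using single commodity flows.
\emph{J. ACM} 56(4), 2009. Preliminary version in \emph{STOC}, 2006.

\bibitem[LTW24]{LTW24}
L.~C. Lau, K.~C. Tung, and R.~Wang.
Fast algorithms for directed graph partitioning using flows and reweighted eigenvalues.
In \emph{SODA}, 2024.

\bibitem[Lou10]{Lou10}
A.~Louis.
Cut-matching games on directed graphs.
arXiv:1010.1047, 2010.

\bibitem[LM15]{LM15}
S.~Lovett and R.~Meka.
Constructive discrepancy minimization by walking on the edges.
\emph{SIAM J. Comput.} 44(5), 2015.

\bibitem[OSV12]{OSV12}
L.~Orecchia, S.~Sachdeva, and N.~K. Vishnoi.
Approximating the exponential, the Lanczos method and an $\widetilde O(m)$-time spectral algorithm for balanced separator.
In \emph{STOC}, 2012.

\bibitem[OSVV08]{OSVV08}
L.~Orecchia, L.~J. Schulman, U.~V. Vazirani, and N.~K. Vishnoi.
On partitioning graphs via single commodity flows.
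In \emph{STOC}, 2008.

\bibitem[SW19]{SW19}
T.~Saranurak and D.~Wang.
Expander decomposition and pruning: Faster, stronger, and simpler.
In \emph{SODA}, 2019.

\bibitem[Sen12]{Sen12}
P.~Sen.
Achieving the Han--Kobayashi inner bound for the quantum interference channel.
In \emph{ISIT}, 2012.

\bibitem[She09]{She09}
J.~Sherman.
Breaking the multicommodity flow barrier for $O(\sqrt{\log n})$-approximations to sparsest cut.
In \emph{FOCS}, 2009.

\bibitem[ST83]{ST83}
D.~D. Sleator and R.~E. Tarjan.
A data structure for dynamic trees.
\emph{J. Comput. Syst. Sci.} 26(3), 1983.

\bibitem[SYY25]{SYY25}
T.~Soma, M.~Ye, and Y.~Yoshida.
$O(\log n)$-approximation algorithms for bipartiteness ratio.
arXiv:2507.12847, 2025.

\bibitem[SJ26]{SJ26}
J.~Spalding-Jamieson.
Optimal average distortion for non-expansive embeddings of Euclidean metrics into the line: With applications to cut-matching games and vertex expansion.
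arXiv:2610.41945, 2026.

\bibitem[Tre12]{Tre12}
L.~Trevisan.
Max cut and the smallest eigenvalue.
\emph{SIAM J. Comput.} 41(6), 2012.

\bibitem[Tro09]{Tro09}
J.~A. Tropp.
Column subset selection, matrix factorization, and eigenvalue optimization.
In \emph{SODA}, 2009.

\bibitem[Vau26]{Vau26}
T.~Vaughn.
Cut-matching with attenuation: Faster expander decompositions and approximate max flow.
arXiv:2611.36753, 2026.

\end{thebibliography}
\end{document}
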